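\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb, amsthm}
\usepackage{hyperref}
\hypersetup{colorlinks=true}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{para}[thm]{--}

\numberwithin{equation}{thm}

\newcommand{\IA}{\mathbb A}
\newcommand{\IC}{\mathbb C}
\newcommand{\IN}{\mathbb N}
\newcommand{\IP}{\mathbb P}
\newcommand{\IQ}{\mathbb Q}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\bM}{\mathbf M}
\newcommand{\one}{\mathbf 1}

\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
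\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}

\newcommand{\rC}{\mathrm C}
\newcommand{\rI}{\mathrm I}

\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}

\newcommand{\eps}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Telescoping sums and formal periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that geometrically convergent balanced hypergeometric series, taken modulo telescoping, form a ring isomorphic to the ring of formal periods of Nori motives. We deduce that the series for $1/\pi$ of Ramanujan and of the Chudnovskys have Wilf--Zeilberger proofs in several summation indices.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and overview}

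Throughout, $\Qbar$ is the field of algebraic numbers in $\IC$, and $(a)_n=a(a+1)\cdots(a+n-1)$. By a \emph{term} we mean a function $t\colon\IZ^d\to\Qbar$ which vanishes outside the set $P$ of lattice points of a rational polyhedron, and is given on $P$ by
\begin{equation}\label{Eqn:Term}
t(k)=c\,\xi_1^{k_1}\cdots\xi_d^{k_d}\prod_j (a_j)_{\ell_j(k)}^{\,\eps_j}.
\end{equation}
Here $c$ and the $\xi_i$ are non-zero algebraic numbers, the $a_j$ are positive rational numbers, and $\eps_j=\pm1$. The $\ell_j$ are affine forms with integer coefficients which are non-negative on $P$, and we impose the balancing condition that $\sum\eps_j\ell_j$ is constant on $P$. A term is \emph{convergent} if $t(k)=O(\rho^{|k|})$ for some $\rho<1$, where $|k|=\sum|k_i|$. Let $\cT$ be the vector space spanned by the convergent terms in any number of indices. A function of some indices is regarded as a function of more indices, supported where the new ones vanish.

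The sum $\Sigma(t)$ of the values of an element $t\in\cT$ is zero for an evident reason if
\begin{equation}\label{Eqn:Certificate}
t=\Delta_1g_1+\cdots+\Delta_ng_n\qquad\text{with } g_1,\ldots,g_n\in\cT,
\end{equation}
where $\Delta_ig(k)=g(k_1,\ldots,k_i+1,\ldots)-g(k)$. We call \eqref{Eqn:Certificate} a \emph{certificate} for $t$. To prove identities by exhibiting certificates is the principle of the method of Wilf and Zeilberger \cite{WZ92, Zei93}. Which identities between infinite series can be proved in this way? This is the problem of computing the quotient
$$\cW=\cT\Big/\sum_i\Delta_i\cT,$$
which is a ring for the product of series in disjoint sets of indices. We solve it in Theorem~\ref{Thm:Main}.

\begin{mainthm}
Let $\cP$ be the ring of formal periods of Nori motives over $\Qbar$, and let $\per\colon\cP\to\IC$ be the period map. There is an isomorphism of $\Qbar$-algebras
$$\iota\colon\cP\xrightarrow{\:\:\cong\:\:}\cW$$
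such that $\Sigma\circ\iota=\per$.
\end{mainthm}

In particular, the period conjecture in the form given by Kontsevich and Zagier in \cite[\S4.1]{KZ01}, which says that $\per$ is injective, is equivalent to the statement that every element of $\cT$ with sum zero has a certificate. We do not prove that conjecture. The main theorem is unconditional, and it turns each known case of the conjecture into a supply of certificates.

\begin{para}\label{Par:IntroRamanujan}
The standard test for the method is Ramanujan's list of series for $1/\pi$ in \cite{Ram14}, with its later extensions \cite{BB87, CC88}. Ekhad and Zeilberger \cite{EZ94} proved the simplest formula of this shape by telescoping. Guillera \cite{Gui06, Gui10} did so for a number of others, and Au \cite{Au23} has treated many related series. Whether telescoping proves all Ramanujan-type formulas has remained an open question; see \cite{Zud08} for a survey of the subject. As far as we know, no such proof was available for the Chudnovskys' formula
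\begin{equation}\label{Eqn:Chudnovsky}
\sum_{k\geq0}R(k)=\frac1\pi,\qquad R(k)=\frac{(-1)^k\,(6k)!}{(3k)!\,k!^3}\cdot\frac{545140134\,k+13591409}{426880\sqrt{10005}\cdot640320^{3k}}.
\end{equation}
To make this an identity between series, we write $\pi$ as the sum of
\begin{equation}\label{Eqn:Pi}
\Pi(j)=\frac{\sqrt{12}\,(-1/3)^j}{2j+1}\qquad(j\geq0).
\end{equation}
Theorem \ref{Thm:Ramanujan} states that $R(k)\Pi(j)-\one_{k=j=0}$ has a certificate, and that the same holds for every geometrically convergent series of Ramanujan type. Theorem \ref{Thm:Gauss} gives certificates for the algebraic values of Gauss's hypergeometric series, such as
$${}_2F_1\Big(\frac1{12},\frac5{12};\frac12;\frac{1323}{1331}\Big)=\frac34\sqrt[4]{11},$$
which Beukers and Wolfart \cite{BW88} obtained from modular forms. Our certificates involve several terms and many auxiliary indices. We do not claim that they can be compressed into a WZ pair, which has a single auxiliary index.
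\end{para}

\begin{para}
The result closest to the main theorem is Ayoub's presentation of $\cP$ by integrals of algebraic functions over cubes, with Stokes' formula as the only relation and with $2\pi i$ formally inverted \cite{Ayo14a, Ayo14b}. We use it as Theorem \ref{Thm:Ayoub}. The main theorem is a discrete counterpart, in which nothing needs to be inverted.

On the side of series, Zeilberger \cite{Zei93} introduced the cohomological view of telescoping, and the closed forms with rational coefficients are classified in two variables in \cite{Che18}. For terminating sums, the link with geometry is known at the level of generating functions. Garoufalidis \cite{Gar09} shows that balanced multisums give $G$-functions, and Bostan, Lairez and Salvy \cite{BLS17} show that multiple binomial sums give exactly the diagonals of rational functions. These results do not describe the relations between infinite sums which telescoping produces.
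\end{para}

\begin{para}
The proof rests on the fact that additional indices make room for operations which a single hypergeometric term does not support. By leaving some indices unsummed we obtain rings $\cW_X$ which behave like rings of holomorphic functions of variables $X$. A polynomial $1-q$ with small $q$ is invertible in $\cW_X$. Its inverse is the multinomial series, and the certificate is Pascal's rule. A residue formula then embeds all algebraic functions into $\cW_X$. Stokes' formula holds there by a shift of indices, so integrals over cubes define elements of $\cW$. The class of $2\pi i$ turns out to be invertible, because the integrality of the Chern number of a line bundle on a torus can be proved within this calculus. This gives the map $\iota$.

In the other direction, we write binomial coefficients as Cauchy integrals and their inverses as Euler integrals. The difficulty is that every term of the resulting certificate must converge, however slowly the given series does. We cut the domain of summation into thin cones, and use for each cone contours which pass near the corresponding saddle points. Many choices are made on the way. The formal period which comes out does not depend on them, by the theorem of the fixed part for Nori motives.
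\end{para}

\section{Formal periods}

We recall the two descriptions of formal periods which we need, and use them to attach a formal period to certain power series. Varieties are defined over $\Qbar$, and motives have rational coefficients.

\begin{para}
Let $X$ be a finite set of variables, each declared to be a \emph{disc variable} or a \emph{circle variable}. Let $K_X$ be the corresponding product of closed unit discs and unit circles. We write $\Qbar[X]$ for the ring of polynomials in which negative powers of the circle variables are allowed, and consider the rings
$$\Qbar[X]\subseteq\cR_X\subseteq\cA_X\subseteq\cO_X.$$
The ring $\cO_X$ consists of the germs of holomorphic functions along $K_X$, the ring $\cA_X$ of those which are algebraic over $\Qbar(X)$, and $\cR_X$ is obtained from $\Qbar[X]$ by inverting the polynomials without zeroes on $K_X$. For $f\in\cO_X$, let $\|f\|$ be the sum of the absolute values of its Laurent coefficients. The letters $s,u,z,\zeta$, when they name variables, stand for disc variables or tuples of them.
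\end{para}

\begin{lem}\label{Lem:Approx}
The following statements hold.
\begin{enumerate}
\item[(a)] If $h_1,\ldots,h_r\in\cO_X$ have no common zero on $K_X$, there are $b_i\in\Qbar[X]$ with $\|1-\sum b_ih_i\|<\frac12$.
\item[(b)] Let $z_1,\ldots,z_n\in X$, and let $h\in\cO_X$ have algebraic restrictions to all faces $z_i=0$ and $z_i=1$. Then $h$ is a uniform limit on $K_X$ of elements of $\cA_X$ with the same restrictions.
\item[(c)] Let $\Omega\subseteq\IC$ be open. Every path in $\Omega$ with algebraic end points is homotopic to the restriction to $[0,1]$ of some $p\in\cA_z$ which maps the closed disc into $\Omega$.
\end{enumerate}
\end{lem}

\begin{proof}
The completion of $\Qbar[X]$ is a Banach algebra which contains $\cO_X$ and has spectrum $K_X$. The $h_i$ generate its unit ideal, which gives (a). For (b), linear interpolation in each $z_i$ writes $h$ as $h_0+h_1\prod z_i(1-z_i)$ with $h_0\in\cA_X$, and we approximate $h_1$ by polynomials. For (c), we may take $\Omega$ bounded and connected, so that there is a covering map $\varphi$ from the open unit disc to $\Omega$. We may arrange that the path lifts to a path from $0$ to some point $a$, and we apply (b) to $\varphi(az)$.
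\end{proof}

\begin{para}\label{Par:EtaleModel}
Every $f\in\cA_X$ has an \emph{\'etale model}. By this we mean an affine variety $V$ over $\spec\Qbar[X]$, with a holomorphic section $\sigma$ near $K_X$ along which $V$ is \'etale, and with a regular function whose pull-back by $\sigma$ is $f$. The construction is due to Artin and Mazur. One takes for $V$ the normalisation of the Zariski closure of the graph of $f$. The graph lifts to a section, and the image of this section is open because a normal variety is locally irreducible in the analytic topology.
\end{para}

\begin{para}\label{Par:FormalPeriods}
Let $\bM$ be the tannakian category of Nori motives and $G$ its group for the Betti realisation. The ring $\cP$ is the coordinate ring of the torsor of tensor isomorphisms between the de Rham and the Betti realisation; see \cite[Chapter 13]{HMS17}. It is spanned by matrix coefficients. In particular, a class $\omega\in H^n_{\mathrm{dR}}(U,D)$ and a class $\gamma\in H_n(U,D)$ define a formal period $[\omega,\gamma]$, which $\per$ sends to $\int_\gamma\omega$. The torsor is reduced, and its complex points are the translates of $\per$ by $G(\IC)$. This gives the following criterion.
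\begin{equation}\label{Eqn:Vanishing}
\begin{gathered}
[\omega,\gamma]=0\ \text{ if and only if $\gamma$ lies in a submotive $N\subseteq H_n(U,D)$}\\
\text{such that }\textstyle\int_\delta\omega=0\text{ for all }\delta\in N.
\end{gathered}
\end{equation}
\end{para}

\begin{para}\label{Par:Cubes}
Let $f\in\cA_{z_1,\ldots,z_n}$. Take for $U$ the \'etale locus of a model of $f$, and for $D$ the preimage of the hyperplanes $z_i=0$ and $z_i=1$. The form $f\,dz_1\cdots dz_n$ and the chain $\sigma([0,1]^n)$ define a formal period $[f]\in\cP$, which does not depend on the model. Let $\cP^+$ be the quotient of $\bigcup_n\cA_{z_1,\ldots,z_n}$ by the span of the elements
$$\partial_{z_i}f-f|_{z_i=1}+f|_{z_i=0}.$$
It is a ring for the product of functions in disjoint variables, and $f\mapsto[f]$ is a ring morphism $\cP^+\to\cP$.

A \emph{loop} is a unit $p\in\cA_z$ with $p(0)=p(1)=1$ whose restriction to $[0,1]$ winds once around the origin. By Lemma \ref{Lem:Approx}\,(c), there are loops which map the closed disc into any given neighbourhood of the unit circle. The class $\varpi\in\cP^+$ of $p'/p$ does not depend on the loop. Indeed, given loops $p_0$ and $p_1$, apply Lemma \ref{Lem:Approx}\,(b) to $\exp((1-\zeta)\log p_0+\zeta\log p_1)$. We get a unit $h\in\cA_{z,\zeta}$ which restricts to $p_0,p_1,1,1$ on the four faces, and we use
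\begin{equation}\label{Eqn:Dlog}
\partial_\zeta(\partial_zh/h)=\partial_z(\partial_\zeta h/h).
\end{equation}
The image of $\varpi$ in $\cP$ is the formal period $2\pi i$, and we denote it by the same letter.
\end{para}

\begin{thm}[Ayoub]\label{Thm:Ayoub}
The morphism $\cP^+[\varpi^{-1}]\to\cP$ is an isomorphism.
\end{thm}

This is \cite[Proposition 11]{Ayo14b}. It rests on \cite{Ayo14a} and on the comparison of motivic Galois groups in \cite{CG17}.

\begin{para}\label{Par:Sheaves}
We need three facts about Nori motives over a base. First, they come with the six operations, and with a conservative Betti realisation which commutes with them. There is an abelian category of \emph{motivic sheaves}, which realise to constructible sheaves, and which over a point is $\bM$; see \cite{IM24, Ter24, Tub25}.

Secondly, the motivic local systems on a smooth connected variety $S$ form a tannakian category. Its group maps onto $G$, and the kernel is the Zariski closure of the image of $\pi_1(S(\IC))$. This is the theorem of the fixed part, proved in this form by Jacobsen \cite{Jac}, after work of Nori and of Ayoub \cite{Ayo14a}. The same statement follows for any tannakian subcategory which contains the constant objects.

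Thirdly, let $S\subseteq\IA^1\setminus\{0\}$ be open, and let $\jmath$ be its inclusion into $\IA^1$. On motivic local systems with unipotent monodromy at $0$, the nearby fibre is an exact tensor functor $\psi$ with values in $\bM$. It is the identity on constant objects, and there is a natural morphism $(\jmath_\ast\cV)_0\to\psi(\cV)$. Nearby cycles of Nori motives are treated in \cite{IM24, Pha26}. In the case at hand one can set
$$\psi(\cV)=\varinjlim_r\big(\jmath_\ast(\cV\otimes\Sym^r\cK)\big)_0,$$
where $\cK$ is the Kummer extension of $\IQ(-1)$ by $\IQ$. The product on $\varinjlim\Sym^r\cK$ makes $\psi$ a lax tensor functor, and the remaining assertions are checked on the Betti realisation.
\end{para}

\begin{lem}\label{Lem:Generated}
Let $\cV$ be a motivic local system on $S$ with unipotent monodromy at $0$, and let $N\subseteq\psi(\cV)$ be a submotive. The local subsystem of $\cV$ generated by $N$ is motivic.
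\end{lem}

\begin{proof}
Let $G_S$ be the group of the category of such local systems, for the fibre functor given by $\psi$. The functor $\psi$ defines a section of $G_S\to G$. Hence $G_S$ is the semidirect product of $G$ and the closure of the monodromy, the latter being normal. As $N$ is stable under $G$, the span of its translates by the monodromy is stable under $G_S$.
\end{proof}

The next statement is a principle of analytic continuation for formal periods. It is a relative of the main theorem of \cite{Ayo15}.

\begin{prop}\label{Pro:Continuation}
Let $f=\sum_{j\geq0}f_js^j$ be an element of $\cA_{s,z_1,\ldots,z_n}$. If $[f_j]=0$ for all $j$, then $[f|_{s=1}]=0$.
\end{prop}

\begin{proof}
Let $U\to\IA^1\times\IA^n$ be the \'etale locus of a model of $f$, and let $D\subseteq U$ be the preimage of the hyperplanes $z_i=0$ and $z_i=1$. It has normal crossings relative to the projection $\varphi\colon U\to\IA^1$. If $\nu$ denotes the inclusion of $U\setminus D$, the motivic sheaf $\cH=R^n\varphi_!R\nu_\ast\IQ(n)$ therefore has stalks $\cH_a=H_n(U_a,D_a)$. The cubes $\sigma(\{s\}\times[0,1]^n)$ form a section $\gamma$ of $\cH$ near the closed unit disc.

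A relative cycle $\delta$ in $U_a$ is compact, so the flow of $\partial_s$ moves it to cycles $\delta_s$ in the neighbouring fibres. These represent the germ of section defined by $\delta$. The function $\int_{\delta_s}f\,dz$ is holomorphic near $a$, and its $j$-th derivative at $a$ is $\int_\delta\partial_s^jf\,dz$. We obtain a morphism of sheaves $\Lambda$ from $\cH$ to the sheaf of holomorphic functions.

Let $N\subseteq\cH_0$ be the smallest submotive containing $\gamma_0$. By the hypothesis and \eqref{Eqn:Vanishing}, all the forms $f_j\,dz$ vanish on $N$. Thus $\Lambda$ kills the germs in $N$.

Choose a dense open $S\subseteq\IA^1\setminus\{0,1\}$ on which $\cH$ is a local system $\cV$. Its monodromy at $0$ is quasi-unipotent. After substituting a power of $s$ for $s$, we may suppose that it is unipotent. By Lemma \ref{Lem:Generated}, the image of $N$ in $\psi(\cV)$ generates a motivic local subsystem $\cL\subseteq\cV$. By analytic continuation, $\Lambda$ vanishes on $\cL$, and $\gamma$ is a section of $\cL$ over the part of $S$ near the disc. The kernel of
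$$\cH_1\longrightarrow\big(\jmath_\ast(\cV/\cL)\big)_1$$
is therefore a submotive containing $\gamma_1$. For $\delta$ in this kernel, $\Lambda(\delta)$ vanishes on a punctured neighbourhood of $1$, hence also at $1$. We conclude by \eqref{Eqn:Vanishing}.
\end{proof}

\begin{defn}\label{Def:Value}
Let $\cG$ be the set of series $T=\sum T_js^j\in\Qbar[[s]]$ for which there are an integer $N\geq0$ and a function $f=\sum f_js^j\in\cA_{s,z}$ such that $[f_j]=T_j\varpi^N$ for all $j$. We say that $(f,N)$ \emph{represents} $T$, and we call
$$\val(T)=\varpi^{-N}[f|_{s=1}]\in\cP$$
the \emph{formal value} of $T$.
\end{defn}

Multiplying $f$ by $p'/p$, for a loop $p$ in a new variable, raises $N$ by one. So two representatives of $T$ can be given the same $N$, and Proposition \ref{Pro:Continuation} applied to their difference shows that $\val(T)$ is well defined. The set $\cG$ is a $\Qbar[s]$-algebra stable under $s\partial_s$, and $\val$ is a morphism of $\Qbar$-algebras sending $s$ to $1$.

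\section{Elementary calculus with hypergeometric terms}

In this section we construct the rings $\cW_X$ and their basic operations. Terms are stable under pointwise products and under affine substitutions with integer coefficients. The indicator function $\one_{\ast}$ of a set defined by rational linear inequalities $\ast$ is a term. So are $\ell+a=a\,(a+1)_\ell/(a)_\ell$ and its inverse on the set where $\ell\geq0$, for any rational $a>0$.

\begin{para}
Let $X$ be a set of variables. With each $x\in X$ we associate a \emph{free index} $n_x$, and we keep an infinite supply of other indices, called \emph{bound}. Let $\cT_X$ be the span of the convergent terms $t(n,k)$ in the free indices and finitely many bound ones which vanish whenever the free index of a disc variable is negative. We set
$$\cW_X=\cT_X\Big/\sum_{k_i\text{ bound}}\Delta_{k_i}\cT_X.$$
For empty $X$ this is $\cW$. Sending $t$ to $\sum_{n,k}t(n,k)X^n$ defines a linear map $\Sigma\colon\cW_X\to\cO_X$.
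\end{para}

\begin{lem}\label{Lem:Reindex}
Let $t(n,k)$ and $t'(n,k')$ belong to $\cT_X$. Suppose that there is a bijection between their supports which preserves $n$ and the values, and which is given in both directions by affine maps with rational coefficients. Then $t$ and $t'$ have the same class in $\cW_X$.
\end{lem}

\begin{proof}
Let $\lambda(n,k)$ be a rational affine form which takes integer values on the support of $t$, and let $j$ be an unused index. The function $g=t\cdot(\one_{j\geq1}-\one_{j\geq\lambda+1})$ lies in $\cT_X$, since its second factor is supported on $|j|\leq|\lambda|+1$. We have
$$\Delta_jg=t\cdot\one_{j=0}-t\cdot\one_{j=\lambda}.$$
If the lists $k$ and $k'$ are disjoint, repeated use of this formula shows that $t$ and $t'$ are both equivalent to the same function of $(n,k,k')$, supported on the graph of the bijection. In general, we pass through a copy of $t$ in unused indices.
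\end{proof}

\begin{para}\label{Par:Ring}
Given $t\in\cT$ and an affine map $\nu$ with integer coefficients, we write $\{t(k)X^{\nu(k)}\}$ for the class of $t(k)\one_{n=\nu(k)}$, provided that no negative power of a disc variable occurs. By Lemma \ref{Lem:Reindex}, every class has this form. The product of $t(n,k)$ and $t'(n,k')$, with disjoint lists $k$ and $k'$, is defined to be $t(m,k)\,t'(n-m,k')$, where $m$ is a new list of bound indices. This is bilinear and respects the relations, and it gives
$$\{t(k)X^{\nu(k)}\}\cdot\{t'(k')X^{\nu'(k')}\}=\{t(k)t'(k')X^{\nu(k)+\nu'(k')}\}.$$
Thus $\cW_X$ is a commutative $\Qbar[X]$-algebra, in which multiplication by $x$ shifts $n_x$, and $\Sigma$ is a morphism of algebras.
\end{para}

\begin{para}\label{Par:Operations}
The following operations are defined on $\cT_X$ and pass to $\cW_X$. Their properties are read off from the formula for the product and from Lemma \ref{Lem:Reindex}.
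\begin{enumerate}
\item[(a)] \emph{Multipliers.} A term $\mu(n)$ of at most polynomial growth acts by pointwise multiplication, which we write $F\mapsto\mu\bullet F$. Multiplication by $n_x$ is a derivation $\theta_x$, which extends $x\partial_x$. For a disc variable $z$, multiplication by $n_z$ followed by a shift gives a derivation $\partial_z$. For $c\in\Qbar$ with $0<|c|\leq1$, the multiplier $c^{n_z}$ is a ring morphism which sends $z$ to $cz$ and fixes $\cW_{X\setminus z}$.
\item[(b)] \emph{Ring morphisms.} We can add a variable, turn a disc variable into a circle variable, or replace a circle variable by its inverse. We can also evaluate a disc variable $z$ at $0$, by restricting to $n_z=0$, or at $1$, by declaring $n_z$ to be bound.
\item[(c)] \emph{Integrals.} For a disc variable $z$, the operator $\rI_z$ multiplies by $1/(n_z+1)$ and then declares $n_z$ to be bound. For a circle variable $y$, the operator $\rC_y$ restricts to $n_y=0$. Both are linear over the ring in the remaining variables, and
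\begin{equation}\label{Eqn:Stokes}
\rI_z(\partial_zF)=F|_{z=1}-F|_{z=0},\qquad\rC_y(\theta_yF)=0.
\end{equation}
If $F$ comes from the ring in which $y$ is a disc variable, then
\begin{equation}\label{Eqn:Cauchy}
\rC_y(F)=F|_{y=0}.
\end{equation}
\end{enumerate}
Operations on different variables commute. Under $\Sigma$, the operators $\rI_z$ and $\rC_y$ become the integral over $[0,1]$ and the constant term. We use the same symbols for tuples of variables.
\end{para}

\begin{prop}\label{Pro:Inverse}
Let $q=\sum_ic_iX^{\nu_i}\in\Qbar[X]$ satisfy $\|q\|=\sum|c_i|<1$. Then $1-q$ is invertible in $\cW_X$, with inverse
\begin{equation}\label{Eqn:Inverse}
\big\{t(k)X^{\sum k_i\nu_i}\big\},\qquad t(k)=|k|!\,\prod_i\frac{c_i^{k_i}}{k_i!}\quad(k_i\geq0).
\end{equation}
Moreover, there is $L\in\cW_X$ such that $\theta_xL=\theta_xq/(1-q)$ for all $x\in X$.
\end{prop}

\begin{proof}
The term $t$ converges, because the sum of $|t(k)|$ over $|k|=m$ is $\|q\|^m$. Let $t_i$ be obtained from $t$ by replacing $k_i$ with $k_i-1$. After a shift of $k_i$, the product of \eqref{Eqn:Inverse} and $X^{\nu_i}$ is $\{t_i(k)X^{\sum k_j\nu_j}\}$. The first claim is thus Pascal's rule $t-\sum c_it_i=\one_{k=0}$. For the second, replace $t(k)$ in \eqref{Eqn:Inverse} by $t(k)/|k|$, restricted to $|k|\geq1$, and use $k_it(k)/|k|=c_it_i(k)$.
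\end{proof}

By Lemma \ref{Lem:Approx}\,(a), a polynomial without zeroes on $K_X$ divides a polynomial $1-q$ with $\|q\|<1$. Hence $\cW_X$ is an $\cR_X$-algebra, compatibly with all the ring morphisms in \ref{Par:Operations}.

\section{From integrals to series}

Our next task is to embed $\cA_X$ into $\cW_X$, and to deduce from this the morphism $\iota$. We express algebraic functions as residues of rational ones. This device goes back to Lagrange and Jacobi, and is used in \cite{Goo60, Fur67, DL87}. What has to be checked is that its formal properties hold modulo telescoping.

\begin{defn}
Let $w=(w_1,\ldots,w_m)$ be new disc variables. A \emph{small system} is a tuple $q=(q_1,\ldots,q_m)$ of elements of $\Qbar[X,w]$ such that, for all $i$,
$$\|q_i\|<1\qquad\text{and}\qquad\sum_j\|\partial q_i/\partial w_j\|<1.$$
\end{defn}

At each point of $K_X$, a small system is a contraction of the closed unit polydisc. So the equation $w=q(X,w)$ has a unique solution $w(X)$ in the polydisc. The Jacobian $J=\det(1-\partial q/\partial w)$ has no zero on $K_{X,w}$, and therefore the components of $w(X)$ lie in $\cA_X$. Two small systems in disjoint variables can be juxtaposed to form a single one.

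\begin{lem}\label{Lem:Small}
The following statements hold.
\begin{enumerate}
\item[(a)] Every $f\in\cA_X$ is of the form $g(X,w(X))$, for a small system $q$ and some $g\in\Qbar[X,w]$.
\item[(b)] If $q$ is a small system and $g\in\Qbar[X,w]$ satisfies $g(X,w(X))=0$, then $g$ lies in the ideal of $\cR_{X,w}$ generated by the $w_i-q_i$.
\end{enumerate}
\end{lem}

\begin{proof}
For (a), embed an \'etale model of $f$ into affine space over $\Qbar[X]$, with coordinates $v_1,\ldots,v_m$ of which the first gives $f$. Let $Z$ be a column vector of generators of its ideal. The $m\times m$ minors of $\partial Z/\partial v$ have no common zero along the section $\sigma$. Lemma \ref{Lem:Approx}\,(a) and Cramer's rule give a matrix $M$ over $\Qbar[X,v]$ such that $F=MZ$ has $m$ components and satisfies
$$F(X,\sigma)=0,\qquad\frac{\partial F}{\partial v}(X,\sigma)=(1-h)\cdot\mathrm{id},\qquad\|h\|<\tfrac12.$$
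For a small rational $\eta>0$, choose a vector $v^0$ over $\Qbar[X]$ whose components are within $\eta^2$ of those of $\sigma$, and set $q=w-\eta^{-1}F(X,v^0+\eta w)$. By Taylor's formula, $q-hw$ has norm $O(\eta)$, and its degree in $w$ is bounded. Hence $q$ is small if $\eta$ is small enough. Its solution is $(\sigma-v^0)/\eta$, so $g=v^0_1+\eta w_1$ does the job.

For (b), let $I$ be the ideal of those $h\in\Qbar[X,w]$ for which $hg$ lies in the ideal generated by the $w_i-q_i$. It contains the $w_i-q_i$, so its zeroes on $K_{X,w}$ lie on the graph of $w(X)$. At a point of the graph, the $w_i-q_i$ are part of a system of local coordinates, and $g$ vanishes on their zero set. So $g$ lies in the ideal they generate in the analytic local ring. This ring is flat over $\Qbar[X,w]$, hence the point is not a zero of $I$. By Lemma \ref{Lem:Approx}\,(a), the ideal $I$ contains a unit of $\cR_{X,w}$.
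\end{proof}

\begin{para}
Let $q$ be a small system and let $g\in\cR_{X,w}$. We turn the $w_i$ into circle variables and set
\begin{equation}\label{Eqn:Res}
\res_q(g)=\rC_w\Big(g\,J\,\prod_i(1-q_i/w_i)^{-1}\Big)\in\cW_X.
\end{equation}
For the juxtaposition of systems $q$ and $q'$ in variables $w$ and $w'$, we have
\begin{equation}\label{Eqn:Juxtapose}
\res_{(q,q')}\big(g(X,w)g'(X,w')\big)=\res_q(g)\res_{q'}(g').
\end{equation}
\end{para}

\begin{lem}\label{Lem:Res}
The map $\res_q$ vanishes on the ideal generated by the $w_i-q_i$, and $\res_q(1)=1$.
\end{lem}

\begin{proof}
For $g=(w_i-q_i)h$, the argument of $\rC_w$ is $w_ihJ\prod_{j\neq i}(1-q_j/w_j)^{-1}$. This makes sense with $w_i$ as a disc variable, and it vanishes at $w_i=0$. So the first claim follows from \eqref{Eqn:Cauchy}.

Let $L_i$ be the logarithm attached to $q_i/w_i$ by Proposition \ref{Pro:Inverse}. We have
$$J\prod_i(1-q_i/w_i)^{-1}=\det\Big(\frac{\theta_{w_j}(w_i-q_i)}{w_i-q_i}\Big)=\det(\delta_{ij}-\theta_{w_j}L_i).$$
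This is $1$ plus a signed sum of principal minors of $(\theta_{w_j}L_i)$. Each of these is a Jacobian determinant for commuting derivations, hence is a sum of elements $\theta_{w_j}F_j$. They are killed by $\rC_w$.
\end{proof}

\begin{prop}\label{Pro:Embedding}
The rule $g(X,w(X))\mapsto\res_q(g)$ defines a morphism of $\cR_X$-algebras $\cA_X\to\cW_X$ which is a section of $\Sigma$. It commutes with the derivations, with evaluation at $0$ and $1$, with adding variables, and with turning disc variables into circle variables.
\end{prop}

\begin{proof}
By Lemmas \ref{Lem:Small}\,(b) and \ref{Lem:Res}, for fixed $q$ the class $\res_q(g)$ depends only on the function $g(X,w(X))$. By \eqref{Eqn:Juxtapose} and $\res_q(1)=1$, it does not change when the system is enlarged, so it does not depend on $q$. With Lemma \ref{Lem:Small}\,(a) we get a $\Qbar[X]$-linear map $r\colon\cA_X\to\cW_X$, and \eqref{Eqn:Juxtapose} says that it is multiplicative.

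Evaluation and the two changes of variables preserve small systems and formula \eqref{Eqn:Res}, so they commute with $r$. If $\partial$ is one of the derivations, then $\delta=\partial r-r\partial$ is a derivation $\cA_X\to\cW_X$ which kills $\Qbar[X]$. Applying it to $w=q(X,w)$ gives $(1-\partial q/\partial w)\,\delta(w(X))=0$. The matrix is invertible over $\cA_X$, so $\delta=0$.

Finally, $sq$ is a small system over the variables $(s,X)$. Let $w(s,X)$ be its solution. The vector $\Sigma r(w(s,X))$ is a holomorphic solution of the same equation $w=sq(X,w)$. For small $s$ it lies in the polydisc, so it agrees with $w(s,X)$ for small $s$, and hence for all $s$. Setting $s=1$ shows that $\Sigma r$ is the identity.
\end{proof}

\begin{para}\label{Par:Iota}
From now on we regard $\cA_X$ as a subalgebra of $\cW_X$. By \eqref{Eqn:Stokes}, the rule $f\mapsto\rI_z(f)$ defines a morphism of algebras
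$$\iota\colon\cP^+\longrightarrow\cW,$$
and $\Sigma\iota(f)$ is the integral of $f$ over the cube. We keep the letter $\varpi$ for $\iota(\varpi)$. It remains to invert this element, and for this we first compare the two kinds of integrals.
\end{para}

\begin{lem}\label{Lem:Loop}
Let $x$ and $y$ be circle variables, and let $f\in\cA_{x,y}$. For every loop $p$ with values close enough to the unit circle, the following equality holds in $\cW_y$:
$$\varpi\,\rC_x(f)=\rI_z\big(f(p,y)\,p'/p\big).$$
\end{lem}

\begin{proof}
We omit $y$ from the notation. Let $\Omega$ be an open annulus around $|x|=1$ on which $f$ is holomorphic. Choose rational numbers $0<r<1<R$ in $\Omega$, and suppose that $r<|p|<R$ on the closed disc.

Let $g(x)$ be an algebraic function, holomorphic on $\Omega$, which may depend on other variables. Then $\rC_x(g(cx))$ is the same for $c=r,1,R$. Indeed, join two of these values by some $\rho\in\cA_\zeta$ with values in $\Omega$, and apply $\rI_\zeta\rC_x$ to the identity $\partial_\zeta(g(\rho x))=\theta_x(g(\rho x)\rho'/\rho)$.

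We use this for $g(x)=x(f(x)-f(p))/(x-p)$. Put $\kappa_c=cx/(cx-p)$. By \eqref{Eqn:Cauchy} we have $\rC_x(\kappa_r)=0$, and after inverting $x$ also $\rC_x(\kappa_R)=1$. We obtain Cauchy's formula in the form
\begin{equation}\label{Eqn:CauchyFormula}
f(p)=\rC_x\big(f(Rx)\kappa_R-f(rx)\kappa_r\big).
\end{equation}
With $v_R=p/(Rx)$ and $v_r=rx/p$, one has
$$\kappa_R\,\frac{p'}p=\frac{p'}p-\frac{\partial_z(1-v_R)}{1-v_R},\qquad\kappa_r\,\frac{p'}p=-\frac{\partial_z(1-v_r)}{1-v_r}.$$
Each $v_c$ has absolute value less than $1$, and has the same restriction to $z=0$ and to $z=1$. Applying $\rI_z\rI_\zeta$ to \eqref{Eqn:Dlog} with $h=1-\zeta v_c$ shows that $\rI_z$ kills the logarithmic derivative of $1-v_c$. So if we multiply \eqref{Eqn:CauchyFormula} by $p'/p$ and apply $\rI_z$, the right-hand side becomes $\varpi\,\rC_x(f(Rx))=\varpi\,\rC_x(f)$.
\end{proof}

\begin{prop}\label{Pro:Unit}
The element $\varpi$ is invertible in $\cW$.
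\end{prop}

\begin{proof}
Write $x=e^{i\alpha}$ and $y=e^{i\beta}$, and consider the Laurent polynomials
$$h_1=\sin\alpha,\qquad h_2=\sin\beta,\qquad h_3=\cos\alpha+\cos\beta-1.$$
They have no common zero on the torus. The map from the torus to the $2$-sphere which they define has degree $\pm1$, since the north pole has a single preimage and it is non-degenerate. So the image of the idempotent matrix
$$e=\frac12+\frac1{2\sqrt{h_1^2+h_2^2+h_3^2}}\begin{pmatrix}h_3&h_1-ih_2\\h_1+ih_2&-h_3\end{pmatrix}$$
over $\cA_{x,y}$ is a line bundle with non-zero Chern number. Set
$$\lambda=\rC_x\rC_y\tr\big(e\,[\theta_xe,\theta_ye]\big)\in\cW.$$
By the Chern--Weil formula, $\Sigma(\lambda)\neq0$. It is therefore enough to show that $\varpi\lambda$ is an integer. With $\tilde e=e(p,y)$ for a suitable loop $p$, Lemma \ref{Lem:Loop} gives
\begin{equation}\label{Eqn:Chern}
\varpi\lambda=\rI_z\rC_y\tr\big(\tilde e\,[\partial_z\tilde e,\theta_y\tilde e]\big).
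\end{equation}

We claim that the image of $\tilde e$ has a nowhere vanishing section $v$, with entries in $\cA_{z,y}$, such that $v|_{z=1}=y^d\,v|_{z=0}$ for some integer $d$. Complex line bundles on a circle are trivial, so the image of $e(1,y)$ has a continuous section without zeroes. Approximating it by Laurent polynomials and applying $e(1,y)$, we get an algebraic one, say $v_0$. Parallel transport, that is, the equation $\partial_zv=[\partial_z\tilde e,\tilde e]\,v$, extends $v_0$ to a holomorphic section without zeroes. At $z=1$ it equals $y^d\exp(\ell(y))v_0$, for some integer $d$ and some $\ell\in\cO_y$. We multiply it by $\exp(-z\ell)$, approximate the result by Lemma \ref{Lem:Approx}\,(b), and apply $\tilde e$. This proves the claim.

We can now write $\tilde e=v\phi$, where $\phi$ is a row vector over $\cA_{z,y}$ with $\phi v=1$. The trace in \eqref{Eqn:Chern} equals $\partial_z(\phi\,\theta_yv)-\theta_y(\phi\,\partial_zv)$. By \eqref{Eqn:Stokes},
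$$\varpi\lambda=\rC_y\big((\phi\,\theta_yv)|_{z=1}-(\phi\,\theta_yv)|_{z=0}\big)=d.$$
\end{proof}

By Theorem \ref{Thm:Ayoub}, the morphism of \ref{Par:Iota} extends to a morphism of algebras $\iota\colon\cP\to\cW$, and $\Sigma\circ\iota=\per$.

\section{From series to integrals}

With an element $t\in\cT$ we associate the power series
$$T_t(s)=\sum_kt(k)\,s^{|k|}\in\Qbar[[s]].$$
The aim of this section is Proposition \ref{Pro:Surjective}, which says that $T_t$ has a formal value and that $\iota$ sends this value to the class of $t$.

\begin{para}\label{Par:Kernels}
For a rational number $\alpha>0$, we call \emph{elementary factors} the following terms on $\IN^2$:
$$h_\alpha^+(a,b)=\frac{(\alpha)_{a+b}}{a!\,(\alpha)_b},\qquad h_\alpha^-(a,b)=\frac{a!\,(\alpha)_b}{(\alpha+1)_{a+b}}.$$
By Stirling's formula, $\log h_\alpha^\pm(a,b)=\pm E(a,b)+O(\log(a+b+2))$, where
$$E(a,b)=(a+b)\log(a+b)-a\log a-b\log b=-\log\sup_{0<r<1}r^a(1-r)^b.$$
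A \emph{kernel} for an elementary factor is a family of functions $\phi_{a,b}=\phi\,g_1^ag_2^b\in\cA_z$ of the following kind.
\begin{enumerate}
\item[$(+)$] Choose a rational number $0<r<1$ and a loop $p$ such that $x=rp$ satisfies $|x|<1$ on the closed disc. Set $g_1=1/x$, $g_2=1/(1-x)$ and $\phi=(1-x)^{-\alpha}x'/x$.
\item[$(-)$] Let $q$ be the denominator of $\alpha$. Choose $v\in\cA_z$ with $v(0)=1$ and $v(1)=0$, put $x=1-v^q$, and read $(1-x)^\alpha$ as $v^{q\alpha}$. Set $g_1=x$, $g_2=1-x$ and $\phi=-\partial_z(1-x)^\alpha$.
\end{enumerate}
Differentiation gives the \emph{contiguity relations}. In the first case they are
\begin{align*}
(a+1)\,\phi_{a+1,b}-(a+b+\alpha)\,\phi_{a,b}&=-\partial_z\big(x^{-a-1}(1-x)^{1-b-\alpha}\big),\\
(b+\alpha)\,\phi_{a,b+1}-(a+b+\alpha)\,\phi_{a,b}&=\partial_z\big(x^{-a}(1-x)^{-b-\alpha}\big),
\end{align*}
and in the second case they are
\begin{align*}
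(a+b+\alpha+1)\,\phi_{a+1,b}-(a+1)\,\phi_{a,b}&=-\partial_z\big(\alpha x^{a+1}(1-x)^{b+\alpha}\big),\\
(a+b+\alpha+1)\,\phi_{a,b+1}-(b+\alpha)\,\phi_{a,b}&=\partial_z\big(\alpha x^{a+1}(1-x)^{b+\alpha}\big).
\end{align*}
The functions differentiated on the right take the same value at $z=0$ and at $z=1$. The left-hand sides vanish if $\phi_{a,b}$ is replaced by $h^\pm_\alpha(a,b)$.
\end{para}

\begin{lem}\label{Lem:Kernels}
A kernel for $h^+_\alpha$ satisfies $[\phi_{a,b}]=h^+_\alpha(a,b)\varpi$, and a kernel for $h^-_\alpha$ satisfies $[\phi_{a,b}]=h^-_\alpha(a,b)$. Given real numbers $a,b\geq0$ and $\eps>0$, there is a kernel for $h^\pm_\alpha$ with
$$\log\sup_{|z|\leq1}|g_1|^a|g_2|^b<\pm E(a,b)+\eps.$$
\end{lem}

\begin{proof}
By the contiguity relations, it suffices to compute $[\phi]$. In the second case it is $1$ by Stokes' formula. In the first case it is $\varpi$, because
$$\partial_\zeta\Big((1-\zeta x)^{-\alpha}\,\frac{x'}x\Big)=\partial_z\Big(\frac{(1-\zeta x)^{-\alpha}-1}\zeta\Big).$$
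For the estimate we use Lemma \ref{Lem:Approx}\,(c). In the first case, choose $r$ so that $r^a(1-r)^b$ is close to its supremum, and then $p$ with values close to the unit circle. In the second case, choose $v$ with values close to the segment $[0,1]$.
\end{proof}

\begin{para}\label{Par:Product}
Consider a product of elementary factors
$$H(m)=\prod_{\nu=1}^nh_\nu\big(a_\nu(m),b_\nu(m)\big),\qquad m\in\IN^r,$$
where the $a_\nu$ and $b_\nu$ are affine forms with coefficients in $\IN$. Let $N$ be the number of factors of type $(+)$. Choose a kernel in a variable $z_\nu$ for each factor. The product of the kernels with indices $(a_\nu(m),b_\nu(m))$ has the form
$$\Phi_m=\Phi_0\,B_1^{m_1}\cdots B_r^{m_r}\qquad\text{with }\Phi_0,B_i\in\cA_{z_1,\ldots,z_n},$$
and $[\Phi_m]=H(m)\varpi^N$. We want to sum these infinitely many identities inside $\cW$. The idea is to divide by $H(m)$. The contiguity relations then say that the quotient does not depend on $m$, and this is a telescoping statement.
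\end{para}

\begin{lem}\label{Lem:Summation}
In the situation of \ref{Par:Product}, let $\xi\in(\Qbar^\times)^r$. Suppose that there are positive rational numbers $c_i$ and $\eta_i$, with $c_i\sup|B_i|<1$ and $\eta_i<1$, such that
$$\frac{\eta^m}{c^mH(m)}\qquad\text{and}\qquad\frac{\xi^mH(m)}{\eta^m}$$
are bounded on $\IN^r$. Then $|\xi_i|\leq c_i$, and the following equality holds in $\cW$:
$$\rI_z\Big(\Phi_0\prod_i(1-\xi_iB_i)^{-1}\Big)=\varpi^N\{\xi^mH(m)\}.$$
\end{lem}

\begin{proof}
The product of the two bounded functions is $(\xi/c)^m$, so $|\xi_i|\leq c_i$. Introduce disc variables $u_1,\ldots,u_r$, with free indices $m_1,\ldots,m_r$. For $e\in\IN^{2n}$, let $H^e$ and $\Phi^e_m$ be defined like $H$ and $\Phi_m$, after adding $e$ to the list of forms $a_\nu,b_\nu$. Put
$$\Psi^e=\sum_m\Phi^e_m(cu)^m=\Phi_0^e\prod_i(1-c_iu_iB_i)^{-1}\in\cA_{u,z},\qquad F^e=\rI_z(\Psi^e)\in\cW_u.$$
The terms $\mu^e(m)=\eta^m/(c^mH^e(m))$ have at most polynomial growth, so they are multipliers.

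We first show that $\mu^e\bullet F^e$ does not depend on $e$. Let $e'$ be obtained by raising one entry of $e$ by $1$, and say that this entry belongs to the $\nu$-th factor. The corresponding contiguity relation involves two affine forms $\lambda(m)$ and $\lambda'(m)$, positive on $\IN^r$, such that $\lambda H^{e'}=\lambda'H^e$. Multiply the relation by the other kernels and by $(cu)^m$, and sum over $m$. We get an identity of functions
$$\lambda(\theta_u)\Psi^{e'}-\lambda'(\theta_u)\Psi^e=\partial_{z_\nu}\chi,$$
where $\chi\in\cA_{u,z}$ is again the sum of a geometric series, and has equal restrictions to $z_\nu=0$ and $z_\nu=1$. By Proposition \ref{Pro:Embedding} and \eqref{Eqn:Stokes}, we get $\lambda\bullet F^{e'}=\lambda'\bullet F^e$. We now apply the multiplier $\mu^{e'}/\lambda=\mu^e/\lambda'$. This proves the claim, and we write $F$ for the common value.

Let $S_i$ be the operator which replaces $m_i$ by $m_i+1$ and restricts to $m_i\geq0$. It is left inverse to multiplication by $u_i$, and every element $Y$ satisfies $Y=Y|_{u_i=0}+u_iS_iY$. From $\Psi^0=\Psi^0|_{u_i=0}+c_iu_iB_i\Psi^0$ we get $S_iF^0=c_iF^e$, where $e$ is the list of the coefficients of $m_i$ in the forms $a_\nu,b_\nu$. Raising $m_i$ by $1$ turns $\mu^0$ into $(\eta_i/c_i)\mu^e$. Therefore $S_iF=\eta_i\,\mu^e\bullet F^e=\eta_iF$, that is,
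$$(1-\eta_iu_i)F=F|_{u_i=0}.$$
Using this for each $i$ in turn, and $F|_{u=0}=\rI_z(\Phi_0)/H(0)=\varpi^N$, we find
$$\mu^0\bullet F^0=\varpi^N\prod_i(1-\eta_iu_i)^{-1}=\varpi^N\{\eta^mu^m\}.$$
Apply the multiplier $\xi^mH(m)/\eta^m$. The right-hand side becomes $\varpi^N\{\xi^mH(m)u^m\}$. The left-hand side becomes $(\xi/c)^m\bullet F^0$, which by \ref{Par:Operations}\,(a) is $\rI_z(\Phi_0\prod(1-\xi_iu_iB_i)^{-1})$. It remains to evaluate at $u=(1,\ldots,1)$.
\end{proof}

\begin{prop}\label{Pro:Surjective}
For every $t\in\cT$, the series $T_t$ lies in $\cG$, and $\iota(\val(T_t))=\{t\}$.
\end{prop}

\begin{proof}
The statement is linear in $t$, and it is clear if $t$ has finite support. After cutting along the coordinate hyperplanes and changing signs of indices, we may suppose that $t$ is a single convergent term \eqref{Eqn:Term} with $P\subseteq\IN^d$.

\underline{Step 1}: \emph{Reduction to elementary factors.} We have
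$$(a)_\ell=h_a^+(\ell,0)\,\ell!,\qquad\ell!\,\ell'!=\frac{(\ell+\ell')!}{h_1^+(\ell,\ell')},\qquad\frac{(\ell+j)!}{\ell!}=j!\,h_{j+1}^+(\ell,0).$$
By the balancing condition, $t$ is therefore a constant times $\xi^k$ times a product of factors $h^+_\alpha$ and their inverses. We remove the inverses with the formula
$$\frac\alpha{h^+_\alpha(a,b)}=\big(h_2^+(a+b,0)+\alpha-1\big)\,h^-_\alpha(a,b).$$
Each summand which arises is bounded by $|t|$ times a polynomial, so it converges. We may thus suppose that $t(k)=\xi^kH(k)$ on $P$, where $H$ is a product of elementary factors whose arguments are non-negative on $P$. Fix $\eps>0$ such that $t(k)=O(e^{-5\eps|k|})$.

\underline{Step 2}: \emph{Choice of the contours.} Let $C$ be the recession cone of the polyhedron defining $P$, and let $C_1$ be its compact slice $|w|=1$. The linear parts $\bar a_\nu,\bar b_\nu$ of the arguments are non-negative on $C$. The function $\beta(w)=\sum_\nu\pm E(\bar a_\nu(w),\bar b_\nu(w))$ is continuous and homogeneous on $C$. For fixed $k_0\in P$ and integral $w\in C$, we have
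\begin{equation}\label{Eqn:Stirling}
\log H(k_0+w)=\beta(w)+O(\log(|w|+2)).
\end{equation}
A choice of kernels defines the homogeneous and upper semicontinuous function
$$M(w)=\sum_\nu\log\sup_{|z_\nu|\leq1}|g_{\nu1}|^{\bar a_\nu(w)}|g_{\nu2}|^{\bar b_\nu(w)}.$$
By Lemma \ref{Lem:Kernels}, for each $v\in C_1$ we can choose kernels and a convex open neighbourhood $\Omega_v$ of $v$ in $C_1$ such that
\begin{equation}\label{Eqn:Thin}
M(w)<\beta(v)+\eps\quad\text{and}\quad\beta(w)>\beta(v)-\eps\qquad\text{for all }w\in\Omega_v.
\end{equation}

\underline{Step 3}: \emph{Subdivision.} Cut $P$ along rational hyperplanes through the origin into finitely many pieces, each contained in a thin cone. By \cite{ES69}, the set of lattice points of a rational polyhedron is a finite disjoint union of sets
$$k_0+\IN v_1+\cdots+\IN v_r$$
with linearly independent $v_i$. For such a set inside one of our pieces, the $v_i$ lie in $C$ and in the closure of the thin cone. As $C_1$ is compact, we can make the cones so thin that the points $v_i/|v_i|$ lie in a single $\Omega_v$. By linearity, it suffices to treat the restriction of $t$ to one such set, with $r\geq1$. We keep the name $t$ for it.

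\underline{Step 4}: \emph{Summation.} Substituting $k=k_0+\sum m_iv_i$ and using the kernels chosen for $v$, we are in the situation of \ref{Par:Product}. Put $d_i=|v_i|$, so that $|k|=|k_0|+\sum d_im_i$. By \eqref{Eqn:Stirling} and \eqref{Eqn:Thin},
$$\sup|B_i|<e^{(\beta(v)+\eps)d_i},\qquad 1/H(m)=O\big(e^{-(\beta(v)-2\eps)\sum d_im_i}\big).$$
Choose rational numbers $c_i$ and $\eta_i$ with
$$e^{-(\beta(v)+2\eps)d_i}<c_i<e^{-(\beta(v)+\eps)d_i},\qquad e^{-5\eps d_i}<\eta_i<e^{-4\eps d_i}.$$
The hypotheses of Lemma \ref{Lem:Summation} then hold, with the numbers $\xi^{v_i}$ in place of the $\xi_i$. In particular
$$f=\xi^{k_0}s^{|k_0|}\,\Phi_0\prod_i\big(1-\xi^{v_i}s^{d_i}B_i\big)^{-1}$$
lies in $\cA_{s,z}$. Since $[\Phi_m]=H(m)\varpi^N$, the pair $(f,N)$ represents $T_t$. Lemmas \ref{Lem:Summation} and \ref{Lem:Reindex} give $\iota([f|_{s=1}])=\varpi^N\{t\}$, and we divide by $\varpi^N$.
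\end{proof}

\section{The completeness question for telescoping}

We can now prove the main theorem. We then combine it with two transcendence theorems to obtain the certificates announced in \ref{Par:IntroRamanujan}.

\begin{thm}\label{Thm:Main}
The morphism $\iota\colon\cP\to\cW$ is an isomorphism, and its inverse sends $\{t\}$ to $\val(T_t)$. An element $t\in\cT$ therefore has a certificate if and only if $\val(T_t)=0$.
\end{thm}

\begin{proof}
By Proposition \ref{Pro:Surjective}, the map $t\mapsto\val(T_t)$ is defined on $\cT$, and $\iota$ is surjective. Let $t'$ be obtained from $t$ by replacing $k_i$ with $k_i+1$. If $t$ is supported on $k_i\geq1$, then $T_t=sT_{t'}$. If it is supported on $k_i\leq0$, then $T_{t'}=sT_t$. In both cases the formal values agree. So we get a linear map $\vartheta\colon\cW\to\cP$ with $\iota\vartheta=\mathrm{id}$.

We claim that $\vartheta\iota([f])=[f]$ for all $f\in\cA_z$. Write $f=g(z,w(z))$, for a small system $q$ and a polynomial $g$. Let $w(s,z)$ be the solution of the small system $sq$, let $J_s$ be its Jacobian, and put $\tilde f=g(z,w(s,z))$. By \eqref{Eqn:Res},
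$$\rI_z(\tilde f)=\rI_z\rC_w\Big(g\,J_s\prod_i(1-sq_i/w_i)^{-1}\Big).$$
Expand $gJ_s$ into monomials, indexed by $\beta$, and expand the inverses by \eqref{Eqn:Inverse}. This uses one bound index for each monomial of each $sq_i$, and each of these monomials has degree one in $s$. The operator $\rC_w$ imposes linear equations on the indices, and $\rI_z$ divides by affine forms. Hence
$$\rI_z(\tilde f)=\sum_\beta\big\{t_\beta(k)\,s^{e_\beta+|k|}\big\}$$
for finitely many convergent terms $t_\beta$ and integers $e_\beta\geq0$. Setting $s=1$ gives $\iota([f])=\sum\{t_\beta\}$. Applying $\Sigma$ instead shows that the integral of $\tilde f$ over the cube is the series $\sum s^{e_\beta}T_{t_\beta}$. Now the Taylor coefficients of $\tilde f$ with respect to $s$ are polynomials in $z$, and the formal period of a polynomial is its integral, an algebraic number. So $(\tilde f,0)$ represents this series, and
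$$\vartheta\iota([f])=\sum_\beta\val(T_{t_\beta})=[\tilde f|_{s=1}]=[f].$$

By Theorem \ref{Thm:Ayoub}, every element of $\cP$ has the form $\varpi^{-N}[f]$. If $\iota$ kills it, then $\iota$ kills $[f]$, and so $[f]=0$. Thus $\iota$ is injective.
\end{proof}

\begin{para}\label{Par:RamanujanType}
Let $\sigma\in\{\frac12,\frac13,\frac14,\frac16\}$, and define $U(x,y)$ by the following table.
$$\begin{array}{c|cccc}
\sigma&\frac12&\frac13&\frac14&\frac16\\[1mm]\hline
\rule{0pt}{7mm}U&\dfrac{x(1+y)^2}{4y}&\dfrac{x(2+y)^3}{27y}&\dfrac{y+xy^{-1}}2&\dfrac{2y+xy^{-2}}3
\end{array}$$
For $x\neq0,1$, the equation $v^2=y^2(1-U(x,y))$ defines an elliptic curve $E_{\sigma,x}$. If $|x|<1$, then $|U|<1$ on the circle $|y|=1$. Expanding $(1-U)^{-1/2}=\sum\binom{2m}m(U/4)^m$ and taking constant terms gives
\begin{equation}\label{Eqn:Elliptic}
{}_2F_1(\sigma,1-\sigma;1;x)=\frac1{2\pi i}\int_{|y|=1}\frac{dy}v.
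\end{equation}
We say that a term is \emph{of Ramanujan type} if it has the form
$$R(k)=\frac{(\frac12)_k(\sigma)_k(1-\sigma)_k}{k!^3}\,(Ak+B)\,\xi^k\qquad(k\geq0),$$
with $A,B,\xi\in\Qbar$ and $0<|\xi|<1$, and if $E_{\sigma,x}$ has complex multiplication for $x=\frac12(1-\sqrt{1-\xi})$. Strictly speaking, $R$ is a linear combination of two convergent terms. The series of this shape in \cite{Ram14, BB87, CC88} are constructed from singular moduli, so they satisfy the last condition. For \eqref{Eqn:Chudnovsky} we have $\sigma=\frac16$, and the curve has $j$-invariant $1728/\xi=-640320^3$, which belongs to the discriminant $-163$.
\end{para}

\begin{thm}\label{Thm:Ramanujan}
Let $R$ be of Ramanujan type with $\Sigma(R)=1/\pi$, and let $\Pi$ be the term \eqref{Eqn:Pi}. Then $R(k)\Pi(j)-\one_{k=j=0}$ has a certificate.
\end{thm}

\begin{proof}
The series $T_\Pi$ is represented by $(\sqrt{12}/(1+sz^2/3),0)$. At $s=1$ this function is $p'/(2ip)$, for the loop $p=(\sqrt3+iz)^6/(\sqrt3-iz)^6$. Hence $\val(T_\Pi)=\varpi/(2i)$. By Theorem~\ref{Thm:Main}, it remains to show that $\val(T_R)=2i/\varpi$.

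Put $x(s)=\frac12(1-\sqrt{1-\xi s})$. This function lies in $\cA_s$, and its absolute value is less than $\frac12$ on the disc. Let $F(s)={}_2F_1(\sigma,1-\sigma;1;x(s))$ and $E=E_{\sigma,x(1)}$. Clausen's formula gives
$$T_R=(As\partial_s+B)F^2=2A\,F\,s\partial_sF+BF^2.$$

For a loop $p$ with values close to the unit circle, the function $f=(1-U(x(s),p))^{-1/2}p'/p$ lies in $\cA_{s,z}$. Write $U(0,y)=ry$. If $r=0$, the coefficients $f_j$ are Laurent polynomials in $p$, multiplied by $p'/p$. Otherwise $r$ is $\frac12$ or $\frac23$, and the $f_j$ are linear combinations of the functions $\phi_{a,b}$ in the kernel for $h^+_{1/2}$ defined by $r$ and $p$. In both cases $[f_j]\in\Qbar\varpi$. By \eqref{Eqn:Elliptic}, the pair $(f,1)$ represents $F$, and so $(s\partial_sf,1)$ represents $s\partial_sF$.

It follows that $\varpi\val(F)$ and $\varpi\val(s\partial_sF)$ are formal periods of $E$, given by differentials of the first and second kind along a closed path. So $\val(T_R)$ lies in the ring $\cP(E)\subseteq\cP$ of formal periods of the tannakian category generated by $H^1(E)$. This ring also contains $\varpi^{-1}$.

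As $E$ has complex multiplication, the group of this category is contained in a torus of dimension two. By Chudnovsky's theorem \cite{Chu80}, the periods and quasi-periods of $E$ generate a field of transcendence degree two. So the group is the whole torus, $\cP(E)$ is a domain of dimension two, and $\per$ is injective on it. Both $\val(T_R)$ and $2i/\varpi$ have period $1/\pi$, hence they are equal.
\end{proof}

\begin{thm}\label{Thm:Gauss}
Let $a,b,c$ be positive rational numbers such that neither $b$ nor $c-b$ is an integer, and let $\xi\in\Qbar$ satisfy $0<|\xi|<1$. Consider the term
$$t(k)=\frac{(a)_k(b)_k}{(c)_k\,k!}\,\xi^k\qquad(k\geq0).$$
If its sum $\lambda={}_2F_1(a,b;c;\xi)$ is algebraic, then $t-\lambda\one_{k=0}$ has a certificate.
\end{thm}

\begin{proof}
By Lemma \ref{Lem:Approx}\,(c), Pochhammer's contour around $0$ and $1$ is represented by some $x\in\cA_z$ which avoids $0$ and $1$ and satisfies $|\xi x|<1$ on the disc. Put
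$$f=x^{b-1}(1-x)^{c-b-1}(1-\xi sx)^{-a}\,x'\in\cA_{s,z},\qquad\beta=[f_0].$$
Stokes' formula for $x^{b+j}(1-x)^{c-b}$ gives $(c+j)[x^{j+1}f_0]=(b+j)[x^jf_0]$, and therefore $[f_j]=t(j)\beta$. Take a representative $(g,N)$ of $T_t$ in other variables. Proposition \ref{Pro:Continuation} applies to the difference between $f_0g$ and the product of $f$ with $N$ factors $p'/p$. It shows that
$$[f|_{s=1}]=\beta\val(T_t).$$

Both $[f|_{s=1}]$ and $\beta$ are formal periods of the first cohomology of curves, and $[f|_{s=1}]-\lambda\beta$ has period zero. By the theorem of Huber and W\"ustholz \cite[Chapter 13]{HW22}, the map $\per$ is injective on the span of such formal periods. So $\beta\,(\val(T_t)-\lambda)=0$.

The form $x^{b-1}(1-x)^{c-b-1}dx$ lives on a cyclic cover of $\IP^1\setminus\{0,1,\infty\}$. Its class lies in the eigenspace of a non-trivial character of the covering group, and this eigenspace has dimension one. Hence $G(\IC)$ acts on $\beta$ through a character. The period of $\beta$ is a non-zero multiple of $\Gamma(b)\Gamma(c-b)/\Gamma(c)$, so it is not zero. Thus $\beta$ vanishes nowhere on the torsor, and is a unit of $\cP$. We get $\val(T_t)=\lambda$, and Theorem \ref{Thm:Main} gives the certificate.
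\end{proof}

\begin{para}
We close with two kinds of series which the main theorem does not cover. The first consists of balanced series whose terms decay only polynomially, such as those defining multiple zeta values. It is natural to ask whether admitting all absolutely summable terms changes the ring $\cW$. The proof of Proposition \ref{Pro:Surjective} gives away a factor $e^{\eps|k|}$, so it cannot decide this. The second consists of series which are not balanced, such as $\sum1/k!$. For these one expects exponential periods to take the place of periods.
\end{para}

\end{document}
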